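\documentclass[10pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\dv}{div}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qbar}{\bar{\Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\ra}{\rightarrow}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{intro}{Theorem}
\theoremstyle{definition}
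\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title{Galois representations attached to superelliptic curves\\
and the $abc$ conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $p\geq 5$ be prime. We deduce from the $abc$ conjecture uniform bounds
for Galois representations attached to cyclic covers of the line of degree
$p$, in families of arbitrarily large dimension. For covers with rational
branch points and no extra endomorphisms we obtain the analogue of Mazur's
isogeny theorem. If the number of branch points is $r+2$, with $r<p$ prime,
we obtain a positive answer to the analogue of Serre's uniformity question.
From $abc$ for points of bounded degree we also deduce the strong uniform
boundedness of torsion for all covers whose Jacobian is geometrically simple.
The main step is a determinant estimate, which shows that a Galois-stable
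subgroup of large order forces the primes of bad reduction to be few in
comparison with the height.
\end{abstract}

\section{Introduction}

Every application of modularity to a Diophantine equation needs a theorem
saying that a residual Galois representation has large image, with a bound
that does not depend on the unknown solution. For Fermat's equation this is
Mazur's isogeny theorem~\cite{mazur}. For $A^4+B^2=C^p$ it is Ellenberg's
theorem on $\Q$-curves~\cite{ellenberg}, later strengthened by
Le~Fourn~\cite{lefourn}. Darmon~\cite{darmon} showed that other generalized
Fermat equations lead to abelian varieties of higher dimension, found in the
Jacobians of cyclic covers of the line, and he conjectured the large image
theorem that is needed for them. All these statements are forms of Serre's
uniformity question~\cite{serre}.

Little is known about that question in higher dimension. For a family over a
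curve, Cadoret and Tamagawa~\cite{ct} bound the $\ell$-adic index uniformly
for each fixed $\ell$. Ellenberg, Hall and Kowalski~\cite{ehk} show, under a
monodromy hypothesis, that each large $\ell$ is exceptional for only finitely
many fibres. Neither theorem bounds $\ell$, and both need a base of dimension
one. Large images for individual superelliptic curves have been obtained by
Upton~\cite{upton} and Goodman~\cite{goodman}.

In this paper we bound $\ell$ uniformly over the whole moduli space of curves
\begin{equation}
C:\quad y^p=c\prod_{i=1}^{n-1}(x-a_i)^{\mu_i},
\label{eq:curve}
\end{equation}
where $p\geq5$ is prime. This space has dimension $n-3$. The one Diophantine
input is the $abc$ inequality
\begin{equation}
h(a)\leq\frac{1+\epsilon}{[F:\Q]}\Big(\log|D_F|+\sum_v\log Nv\Big)+O(1),
\qquad a\in F\smallsetminus\{0,1\}.
\label{eq:abc}
\end{equation}
Here $F$ is a number field of discriminant $D_F$, $h$ is the absolute
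logarithmic height, and $v$ runs over the finite places at which $a$ or $1-a$
is not a unit. By \emph{$abc$ for $K$} we mean \eqref{eq:abc} for $F=K$, with
a constant depending on $K$ and $\epsilon>0$. By \emph{$abc$ in bounded
degree} we mean \eqref{eq:abc} with a constant depending only on $[F:\Q]$ and
$\epsilon$, as conjectured by Vojta~\cite{vojta}. A proof of the latter has
been announced in a preprint of OpenAI, as reported in~\cite{report}. We have
not checked that proof, so we keep \eqref{eq:abc} as a hypothesis.

Suppose that $K$ contains $c$, the $a_i$ and the $p$th roots of unity; we
then say that $C$ is \emph{split} over $K$. The ring of cyclotomic integers
$\Z[\zeta]$ acts on the Jacobian $J$ of $C$. Each prime $\lambda\nmid p$ of
this ring gives a representation
\[
\bar\rho_{C,\lambda}:\Gal(\bar K/K)\ra\GL_r(\F_\lambda),\qquad r=n-2.
\]
We call $J$ \emph{general} if every geometric endomorphism commuting with
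$\zeta$ lies in $\Z[\zeta]$. This condition takes the place of the absence of
complex multiplication.

\begin{intro}[Theorem \ref{th:serre}]
Let $p\geq5$ and $r<p$ be primes, and assume $abc$ for $K$. There is a
constant $\ell_0(K,p)$ with the following property. If $C$ is split over $K$
with $r+2$ branch points, $J$ is general, and $\lambda$ divides a prime
$\ell>\ell_0$, then the image of $\bar\rho_{C,\lambda}$ contains a
$\GL_r(\bar\F_\ell)$-conjugate of $\SL_r(\F)$ or $\SU_r(\F)$, for some finite
field $\F$ of characteristic $\ell$. If $\ell\equiv1\pmod p$, it contains
$\SL_r(\F_\ell)$.
\end{intro}

The next two theorems allow any number of branch points.

\begin{intro}[Theorem \ref{th:isogeny}]
Let $p\geq5$ be prime, let $n\geq4$, and assume $abc$ for $K$. If $C$ is
split over $K$ and $J$ is general, then $J$ has no $K$-rational subgroup of
prime order $\ell>\ell_0(K,p,n)$.
\end{intro}

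\begin{intro}[Theorem \ref{th:torsion}]
Assume $abc$ in bounded degree. Let $C$ be a curve of genus $g\geq 2$ over a
number field $K$ of degree $d$ which is geometrically a cyclic cover of the
line of prime degree at least $5$. If its Jacobian $J$ is geometrically
simple, then $|J(K)_{\rm tors}|$ is bounded in terms of $g$ and $d$ alone.
\end{intro}

The hypotheses on $J$ are the typical ones. For example, when all $\mu_i=1$
and $n\geq6$, the generic Jacobian has endomorphism ring $\Z[\zeta]$ by a
theorem of Zarhin~\cite{zarhin}.

Mazur's method is not available here, and we proceed differently. The
cross-ratios of the branch points are $p$th powers in the field of definition
of $J[p]$. Since $3/p<1$, inequality \eqref{eq:abc} shows that the primes with
non-scalar inertia account for a positive proportion of the height of $C$. At
such a prime the reduction of $J$ breaks into pieces. A Galois-stable subspace
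$W\subset J[\lambda]$ whose dimension is prime to $r$ cannot be shared among
the pieces in proportion to their dimensions. This imbalance makes a
determinant of theta functions, evaluated at points of $W$, so divisible that
it violates the product formula.

The deduction of torsion bounds from inequalities of Szpiro type goes back to
Frey and to Hindry and Silverman~\cite{hs} for elliptic curves; see also Clark
and Xarles~\cite{cx}. Determinants of sections, combined with zero estimates,
are used by Looper and Yap~\cite{ly} to bound torsion over function fields,
and Section~\ref{s:det} is close in spirit to their work. Our estimate at
primes of potentially good reduction is a version of Heath-Brown's determinant
method~\cite{hb}.

The results fall short of the general uniformity conjectures in several ways.
They depend on \eqref{eq:abc}. They say nothing about $p=2$ or $3$, and so
nothing about elliptic curves or hyperelliptic Jacobians in general. For
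composite $r$ we exclude only the invariant subspaces of dimension prime
to~$r$.

\section{Superelliptic curves and their Jacobians}

Fix a prime $p\geq5$, an integer $n\geq3$, and integers
$0<\mu_1,\dots,\mu_n<p$ whose sum is divisible by $p$. In \eqref{eq:curve} the
$a_i$ are distinct, and we normalize $a_1=0$, $a_2=1$, $a_n=\infty$. Every
cyclic cover of degree $p$ with $n$ rational branch points takes this form
after a change of coordinate. The genus is $g=r(p-1)/2$. We write $P_i$ for the
point above $a_i$, and put $h(C)=\max_{i<n}h(a_i)$.

Let $\zeta$ be the automorphism that multiplies $y$ by a fixed primitive $p$th
root of unity. Each Tate module $T_\ell J$ is free of rank $r$ over
$\Z[\zeta]\otimes\Z_\ell$. Changing $c$ twists the Galois action by a character
with values in $\langle\zeta\rangle$, and every such character arises in this
way.

\begin{defn}
We say that $J$ is \emph{$\zeta$-simple} if its only $\zeta$-stable abelian
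subvarieties over $\Qbar$ are $0$ and $J$.
\end{defn}

A general $J$ is $\zeta$-simple, because the orthogonal projector onto a
$\zeta$-stable subvariety commutes with~$\zeta$.

\begin{lem}
If $\sum c_iP_i$ is principal, then $(c_i)$ is congruent modulo $p$ to a
multiple of $(\mu_i)$. The classes $[P_i-P_j]$ generate $J[1-\zeta]$.
\label{le:branch}
\end{lem}

\begin{proof}
A function with $\zeta$-invariant divisor is an eigenvector of $\zeta$, hence a
power of $y$ times a function of $x$. This gives the first statement. It
follows that the $[P_i-P_j]$ generate a subgroup of $J[1-\zeta]$ of order at
least $p^{n-2}$, which is the order of $J[1-\zeta]$.
\end{proof}

The second part of the next lemma is an instance of the usual descent
map~\cite{schaefer}.

\begin{lem}
Let $C$ be split over a field $k$ of characteristic $0$.
\begin{itemize}
\item[(a)] For every $\tau\in\Gal(\bar k/k)$, the element $\tau^p$ acts
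trivially on $J[p]$.
\item[(b)] If $\Gal(\bar k/k)$ acts on $J[p]$ through $\langle\zeta\rangle$,
then $a_i$ and $1-a_i$ are $p$th powers in $k$ for $3\leq i<n$.
\end{itemize}
\label{le:ptors}
\end{lem}

\begin{proof}
By Lemma~\ref{le:branch}, $\tau$ is trivial on $J[1-\zeta]$, so $\tau-1$ is
divisible by $1-\zeta$ on $T_pJ$. Hence
$\tau^p-1\equiv(\tau-1)^p\equiv0\pmod p$.

For (b), we change $c$ so that $J[p]$ is rational. Since $(1-\zeta)^2$ divides
$p$, the class of $P_i-P_2$ lies in $(1-\zeta)J(k)$. As $C$ has a rational
point, we may write
\[
P_i-P_2=E-\zeta E+\dv f,
\]
where $f\in k(C)$ and $E$ is a $k$-rational divisor avoiding $P_1$ and $P_n$.
Evaluate the $\zeta$-invariant function $x$ on both sides. Weil reciprocity
gives
\[
a_i=x(\dv f)=f(\dv x)=\big(f(P_1)/f(P_n)\big)^p .
\]
For $1-a_i$, use the function $1-x$ and the divisor $P_i-P_1$.
\end{proof}

By (a), inertia at a place not dividing $p$ acts on $J[p]$ through a cyclic
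group of order $1$ or $p$. By Raynaud's criterion~\cite[4.7]{sga7}, $J$ becomes
semistable at that place once this action is trivialized.

For a finite set $\Sigma$ of primes, put $\wt(\Sigma)=\sum_{q\in\Sigma}\log q$.

\begin{lem}
Let $F$ be a number field unramified outside $\Sigma$, and let
$a\in F\smallsetminus\{0,1\}$. Suppose that $p$ divides $v(a)$ and $v(1-a)$ for
every finite place $v$ not above $\Sigma$. If \eqref{eq:abc} holds, then
$h(a)\ll1+\wt(\Sigma)$. The implied constant depends only on $[F:\Q]$ and on
the constant in \eqref{eq:abc} for $\epsilon=1/3$.
\label{le:abc}
\end{lem}

\begin{proof}
The standard bound for the different gives $\log|D_F|\ll1+\wt(\Sigma)$. The
places outside $\Sigma$ that occur in \eqref{eq:abc} are zeros of $a$, of $1-a$
or of $1/a$, of order at least $p$. Their sum, divided by $[F:\Q]$, is
therefore at most $3h(a)/p+O(1)$. Since $\frac43\cdot\frac3p\leq\frac45$, the
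lemma follows.
\end{proof}

\begin{rem}
This is our only use of \eqref{eq:abc}. The factor $1+\epsilon$ could be
replaced by any constant less than $p/3$.
\end{rem}

We also need to measure the height of an abelian variety in a way that passes
to subvarieties. For a place $v$ of a number field $k$, put
$d_v=[k_v:\Q_v]/[k:\Q]$, and give $\C_v$ the absolute value extending the usual
one on $\Q_v$. Let $A/k$ be an abelian variety, and $L$ a symmetric ample line
bundle, trivialized at the origin. We always give $L$ and its powers their
canonical metrics $\|\cdot\|_v$, for which the isomorphisms
$[\nu]^*L\cong L^{\nu^2}$ are isometries.

\begin{defn}
The pair $(A,L)$ has \emph{size at most $H$} if there are finitely many
sections $s_i\in H^0(A,L)$ and numbers $c_v\geq0$, almost all zero, such that
$\sum_vd_vc_v\leq H$ and
\[
\big|\log\max_i\|s_i(x)\|_v\big|\leq c_v\qquad\text{for all $v$ and all }
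x\in A(\C_v).
\]
\label{de:size}
\end{defn}

Size does not increase on passing to an abelian subvariety or to a larger
field, and it is subadditive in products. On $J$ we take for $L$ the square of
the pullback of the Poincar\'e bundle along the graph of the principal
polarization. It is symmetric, and is algebraically equivalent to four times
the theta divisor.

\begin{lem}
If $c=1$, then $(J,L)$ has size $\ll1+h(C)$, with a constant depending only on
$p$ and $n$.
\label{le:size}
\end{lem}

\begin{proof}
The curves \eqref{eq:curve} with $c=1$ form a smooth family over the affine
variety $U$ whose coordinate ring is generated by the $a_i$ and the
$(a_i-a_j)^{-1}$. On the relative Jacobian, $L$ is generated by finitely many
global sections $s_i$. The two sets $\{s_i^4\}$ and $\{[2]^*s_i\}$ both
generate the ample bundle $L^4$. So each member of either set satisfies a monic
homogeneous equation whose coefficients are polynomials over $\OO(U)$ in the
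members of the other set.

On the fibre $J$, the bounded function $f=\log\max_i\|s_i\|_v$ therefore
satisfies $|f(2x)-4f(x)|\leq b_v$, where
\[
b_v=b\log\max_{i\neq j}\big(1,|a_i|_v,|a_i-a_j|_v^{-1}\big)+b'_v .
\]
The constants $b$ and $b_v'$ do not depend on the fibre, and almost all $b'_v$
vanish. It follows that $\sup|f|\leq b_v/3$. Finally
$\sum d_vb_v\ll1+h(C)$.
\end{proof}

\section{Finite subgroups at primes of bad reduction}
\label{s:det}

Nothing in this section depends on $abc$. Let $(A,L)$ be a pair as above, of
dimension $g$ and size at most $H$, and put $\chi=h^0(L)$. Let
$W\subset A(\bar k)$ be a finite Galois-stable subgroup. Let $m=\nu^2$ be a
positive square, and put $M=h^0(L^m)=\chi m^g$.

For a finite place $v$, we define the \emph{gain} $G_v\geq0$ to be the supremum
of the numbers $G$ such that
\[
\big\|\det\big(t_i(w_j)\big)\big\|_v\leq \exp(-MG)
\]
for all $w_1,\dots,w_M\in W$ and all
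$t_1,\dots,t_M\in H^0(A_{\C_v},L^m)$ of supremum norm at most $1$.

\begin{prop}
If no nonzero section of $L^m$ vanishes on $W$, then
\[
\sum_{v\ {\rm finite}}d_vG_v\leq H+\log M .
\]
\label{pr:det}
\end{prop}

\begin{proof}
Let $s$ be a nonzero section among those of Definition~\ref{de:size}. Then
$[\nu]^*s$ is a section of $L^m$ with supremum norm at most $\exp(c_v)$ at $v$.

The theta group of $L^m$ acts irreducibly on $H^0(A_{\bar k},L^m)$
\cite[\S1]{mumford}. By the theorem of the cube, each of its elements
multiplies the canonical metric by a constant, so the elements of finite order
act by isometries at every place. Every element is a scalar times one of finite
order. The translates of $[\nu]^*s$ by elements of finite order therefore
include a basis $t_1,\dots,t_M$, and all $t_i$ have supremum norm at most
$\exp(c_v)$ at each place above $v$.

By hypothesis there are $w_j\in W$ with $\Delta=\det(t_i(w_j))\neq0$. At a
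place above $v$ we have $\log\|\Delta\|\leq M(c_v-G_v)$ if $v$ is finite, and
$\log\|\Delta\|\leq M(c_v+\log M)$ if $v$ is infinite. Torsion points have
canonical height zero, so the weighted sum of $\log\|\Delta\|$ over all places
is zero.
\end{proof}

The point of the proposition is that $H$ is not multiplied by $m$. When its
hypothesis fails, we use a simple zero estimate of a familiar kind
(compare~\cite{philippon}).

\begin{lem}
Suppose that a nonzero section of $L^m$ vanishes on $W$. Let $\mathcal G$ be a
group of possibly semilinear automorphisms of the abelian variety $A_{\bar k}$,
preserving $W$ and the numerical class of $L$. Then $W$ lies in a
$\mathcal G$-stable algebraic subgroup $Y\neq A$ with
\[
[Y:Y^0]\,\deg_LY^0\leq m^g\deg_LA .
\]
\label{le:zero}
\end{lem}

\begin{proof}
Let $D$ be the divisor of the section, and let $V$ be the intersection of the
sets $\sigma D+w$ for $\sigma\in\mathcal G$ and $w\in W$. Then $0\in V\neq A$.
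Let $Y=\bigcap_{x\in V}(V-x)$ be the stabilizer of $V$. It is
$\mathcal G$-stable, and $W\subset Y\subset V$.

The set $Y$ is a finite intersection of divisors numerically equivalent to
$mL$. By B\'ezout's theorem, the sum of $m^{\dim Z}\deg_LZ$ over the components
$Z$ of a closed set does not increase when we intersect with such a divisor.
Starting from $A$, we obtain the bound.
\end{proof}

We now estimate the gain at a place $v$ of residue characteristic $q$. Let
$R\subset\C_v$ be the ring of integers in the completion of a finite extension
of $k_v^{\rm ur}$. Let $\varpi$ be a uniformizer, let $e$ be the ramification
index of $R$ over $\Z_q$, and normalize $\ord\varpi=1$.

\begin{lem}
Suppose that $A$ extends to an abelian scheme $\mathcal A$ over $R$, and that
$W\subset\mathcal A(R)$. Let $\phi\neq0$ be an endomorphism of the special
fibre $\bar A$, and $b$ a positive integer such that $bL-\phi^*L$ is nef. Let
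$g'=\dim\phi(\bar A)$, and let $\bar W$ be the reduction of $W$. Then
\[
G_v\geq\Big(\frac{m}{8gb\,|\phi(\bar W)|^{1/g'}}-1\Big)\frac{\log q}{e}.
\]
\label{le:good}
\end{lem}

\begin{proof}
Let $a_0$ be the least integer exceeding $|\phi(\bar W)|^{1/g'}$. On
$\phi(\bar A)$ the bundle $L^{a_0}$ has at least $a_0^{g'}$ independent
sections, so a nonzero one vanishes on $\phi(\bar W)$. Let $Z$ be twice the
pullback of its divisor under $\phi$, and put $a=2a_0b$. Then $Z$ contains
$\bar W$, the bundle $\OO(Z)$ is globally generated, and $aL-Z$ is nef.

Put $j=\lfloor m/(ga)\rfloor-1$. It suffices to prove that
$G_v\geq j\log q/(2e)$, and we may assume $j\geq1$. Then $m>a$, so $mL-Z$ is
ample and has no $H^1$. Therefore
\[
h^0(Z,L^m)=h^0(L^m)-h^0(L^m(-Z))\leq\chi\big(m^g-(m-a)^g\big)\leq gaM/m .
\]
The same bound holds for $h^0(Z,L^m(-iZ))$ when $i\geq0$, since $\OO(iZ)$ has a
section that vanishes on no component of $Z$.

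The canonical metric comes from the extension of $L$ to $\mathcal A$. So the
unit ball of $H^0(A_{\C_v},L^m)$ is generated by $S=H^0(\mathcal A,L^m)$. Let
$I$ be the ideal of $Z$ in $\mathcal A$, and let
$S_j=H^0(\mathcal A,I^jL^m)$. Locally $I$ is generated by a regular sequence
consisting of $\varpi$ and one more element. Hence $\OO/I^j$ has a filtration
with $j(j+1)/2$ quotients, each of the form $\OO_Z(-iZ)$. It follows that
\[
\operatorname{length}(S/S_j)\leq\frac{j(j+1)}2\cdot\frac{gaM}m\leq\frac{jM}2 .
\]
Sections in $S_j$ take values divisible by $\varpi^j$ on $W$. So a determinant
formed with a basis of $S_j$ has order at least $jM$, and one formed with a
basis of $S$ has order at least $jM/2$.
\end{proof}

If $\alpha$ and $\alpha'$ are automorphisms preserving the class of $L$, then
$(\alpha-\alpha')^*L+(\alpha+\alpha')^*L\equiv4L$. So we may take $b=4^i$ when
$\phi$ is a product of $i$ such differences.

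\medskip

Suppose next that $A$ is semistable over $R$, with toric rank $t\geq1$. We
recall the Raynaud uniformization and its theta functions
\cite{bl,gubler,frss}. We have $A^{\rm an}=E^{\rm an}/\Lambda$, where $E$ is an
extension of an abelian scheme $A_0$ by a split torus $T$. Let $X$ be the
character group of $T$. The valuation map $\val:E(\C_v)\ra\Hom(X,\Q)$ is
surjective and identifies $\Lambda$ with a subgroup of finite index in
$\Hom(X,\Z)$. The quotient $\Phi=\Hom(X,\Z)/\Lambda$ is the component group of
the N\'eron model over $R$, and $\val$ induces the specialization map to $\Phi$.

The pullback of $L$ to $E$ descends to an ample bundle $L_0$ on $A_0$. In terms
of $\ord$, the canonical metric differs from the model metric of $L_0$ by a
quadratic polynomial in $\val$. Its homogeneous part is a positive definite
form $Q(u)=\frac12\langle\beta u,u\rangle$, where $\beta\Lambda\subset X$. If
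$\iota=[X:\beta\Lambda]$, then $\chi=\iota\, h^0(L_0)$. Put
$\Lambda'=\beta^{-1}X$. Since $2Q$ is integral on $\Lambda$, we have
\begin{equation}
Q(u)\geq1/(2\chi^2)\qquad\text{for }0\neq u\in\Lambda'.
\label{eq:min}
\end{equation}

A section $s$ of $L^m$ has a Fourier expansion $s=\sum_{\xi\in X}s_\xi e_\xi$.
Here $s_\xi$ is a section of a line bundle on $A_0$ algebraically equivalent to
$L_0^m$, and $e_\xi$ is a fixed nowhere vanishing section of order
$\langle\xi,\val x\rangle$ at $x$. On each fibre of $\val$, the supremum norm of
$s$ is the largest of the supremum norms of its terms. Completing the square,
we find that if $s$ has order at least $b$ everywhere, then
\begin{equation}
\ord\,(s_\xi e_\xi)(x)\geq b+m\,Q(\val x-u_\xi)\qquad\text{for all }x .
\label{eq:gauss}
\end{equation}
The centres $u_\xi$ do not depend on $s$, and they run once through a translate
of $\frac1m\Lambda'$.

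Let $W^f\subset W$ be the subgroup of points that lift to $\val^{-1}(0)$. This
lift is unique. Let $W^t\subset W^f$ consist of the points whose lift lies in
$T$.

\begin{lem}
In this situation the following hold, with constants depending only on $g$ and
$\chi$.
\begin{itemize}
\item[(a)] $|\Phi|\ll(e\,c_v/\log q)^t$.
\item[(b)] There is a constant $\kappa>0$ such that
$G_v\geq(\kappa\delta-1)\log q/(2e)$, where
\[
\delta=\max\Big(\frac m{|W/W^f|^{2/t}},\
\frac1m\Big(\frac{m^g\,|W^t|}{|W|}\Big)^{2/t}\Big).
\]
\end{itemize}
\label{le:toric}
\end{lem}

\begin{proof}
Put $c'=ec_v/\log q$. The sections of Definition~\ref{de:size} have order at
least $-c'$ everywhere, and at each point one of them has order at most $c'$.
By \eqref{eq:gauss} with $m=1$, every rational $u$ satisfies
$Q(u-u_\xi)\leq2c'$ for some $\xi$. So $\Lambda'$ has covering radius
$\ll\sqrt{c'}$, and its Gram determinant for $\beta$ is $\ll c'^{\,t}$. That
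determinant equals $|\Phi|/\iota$, which proves (a).

For (b) we may assume $\kappa\delta\geq1$. Lift each coset of $W^f$ in $W$ to a
translate of the lift of $W^f$. The lifted coset lies in one fibre
$\val^{-1}(u)$, and its image in $A_0$ has $|W^f/W^t|$ points. On this coset,
truncate the Fourier expansion to the terms with
$mQ(u-u_\xi)\leq\kappa\delta$. By \eqref{eq:min} there are
$\ll(m\kappa\delta)^{t/2}$ such terms.

For a fixed $\xi$, the vector of values of $s_\xi e_\xi$ on the coset lies in a
space of dimension at most $\min(\chi m^{g-t},|W^f/W^t|)$. So the linear map
sending $s$ to its truncated values on all of $W$ has rank
\[
\ll(m\kappa\delta)^{t/2}\min\big(|W/W^f|\,m^{g-t},\ |W/W^t|\big)
=\kappa^{t/2}m^g .
\]
For small $\kappa$ this rank is at most $M/2$.

By \eqref{eq:gauss}, a matrix $(t_i(w_j))$ as in the definition of $G_v$ is now
the sum of an integral matrix of rank at most $M/2$ and a matrix whose entries
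have order at least $\kappa\delta$. Expanding by columns, we see that its
determinant has order at least $\kappa\delta M/2$.
\end{proof}

We will use (a) as follows. Suppose that for each $q\in\Sigma$ we have chosen a
place $v\mid q$ and a ring $R$ over which $A$ is semistable, with component
group $\Phi_q$. If $[k:\Q]$, $g$, $\chi$ and the indices $e$ are bounded, then
for $N\geq2$
\begin{equation}
\wt\{q\in\Sigma:\ |\Phi_q|\geq N\}\ll H/N^{1/g}.
\label{eq:phi}
\end{equation}

\section{Large image for split curves}

In this section $K$ is a fixed number field containing the $p$th roots of
unity, and we assume $abc$ for $K$.

\begin{prop}
Fix $n\geq4$ and $D\geq1$. There is a constant $\ell_0=\ell_0(K,p,n,D)$ with the
following property. Let $C$ be split over $K$, with $J$ general. Let $k/K$ be a
Galois extension whose degree is at most $D$ and prime to $p$. Let $\lambda$
divide a prime $\ell>\ell_0$. Then:
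\begin{itemize}
\item[(a)] $J[\lambda]$ has no $\Gal(\bar k/k)$-stable $\F_\lambda$-subspace of
dimension $w$ with $0<w<r$ and $(w,r)=1$;
\item[(b)] if $r$ is prime, then $J[\lambda]$ is an absolutely irreducible
representation of $\Gal(\bar k/k)$.
\end{itemize}
\label{pr:irred}
\end{prop}

\begin{proof}
Twisting by a character changes neither statement, so we take $c=1$. Put
$H=1+h(C)$. Implied constants depend only on $K$, $p$, $n$ and $D$.

We first dispose of curves of small height. Masser and W\"ustholz~\cite{mw}
prove that $J[\ell]$ is a semisimple $\Gal(\bar k/k)$-module, with endomorphism
ring $\End_k(J)\otimes\F_\ell$, as soon as $\ell$ exceeds a fixed polynomial in
$[k:\Q]$ and the Faltings height of $J$. The Faltings height is $\ll H$, by its
comparison with the theta height~\cite{pazuki}. Taking invariants under
conjugation by $\zeta$ commutes with reduction modulo $\ell\neq p$. Since $J$ is
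general, $J[\lambda]$ is then semisimple with endomorphism ring $\F_\lambda$,
and so is absolutely irreducible. We may therefore assume that
\begin{equation}
H\gg\ell^{\,\eta}
\label{eq:large}
\end{equation}
for a constant $\eta>0$.

Let $\Sigma_0$ be the set of primes $q\neq p$ lying below a place of $K$ whose
inertia group does not act on $J[p]$ through $\langle\zeta\rangle$. Apply
Lemma~\ref{le:ptors}(b) over $K_v^{\rm ur}$ at the remaining places
$v\nmid p$, and then apply Lemma~\ref{le:abc} to each $a_i$. We obtain
$H\ll1+\wt(\Sigma_0)$.

For each $q\in\Sigma_0$, choose such a place of $K$, and a place $v$ of $k$
above it. As $p\nmid[k:K]$, the image of inertia on $J[p]$ is the same over $k$
as over $K$. Let $R$ be the ring of integers of the completion of
$k_v^{\rm ur}(J[p])$. Then $J$ is semistable over $R$, and $e$ is bounded.
Remove from $\Sigma_0$ the prime $\ell$ and all $q$ for which $\ell$ divides
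$|\Phi_q|$. By Lemma~\ref{le:size}, \eqref{eq:phi} and \eqref{eq:large}, the
remaining set $\Sigma$ satisfies
\begin{equation}
\wt(\Sigma)\gg H
\label{eq:weight}
\end{equation}
when $\ell$ is large.

Suppose that $W$ is a subspace of the kind excluded in (a). Put
$\theta=|\F_\lambda|^{2/(p-1)}$, so that $|W|^{1/g}=\theta^{w/r}$. Let $m$ be the
largest square with $m^g\deg_LJ<|W|$. Then $m\asymp\theta^{w/r}$. No nonzero
section of $L^m$ vanishes on $W$. Indeed, Lemma~\ref{le:zero} with
$\mathcal G=\langle\zeta\rangle$ would give a group $Y\supset W$, which is finite
because $J$ is $\zeta$-simple, and whose order is less than $|W|$.

We claim that, for large $\ell$ and every $q\in\Sigma$,
\begin{equation}
G_v\gg\theta^{1/r^2}\log q .
\label{eq:gain}
\end{equation}
Since $(w,r)=1$, a fraction with denominator less than $r$ differs from $w/r$
by at least $1/r^2$. We use this in both of the following cases.

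\emph{Suppose $J$ has good reduction over $R$.} A generator of
$\Gal(k_v^{\rm ur}(J[p])/k_v^{\rm ur})$ acts on the special fibre by an
automorphism $\gamma$, which induces the Galois action on torsion of order
prime to $q$ \cite[\S2]{st}. It preserves the polarization, commutes with
$\zeta$, has order $p$, and is not a power of $\zeta$. Since $q\neq\ell$, the
points of $W$ are defined over $R$.

The $\lambda$-adic Tate module is the direct sum of the submodules on which
$\gamma=\zeta^i$, for $i\in\Z/p\Z$. Let $r_i$ be their ranks. Then
$\sum r_i=r$, and each $r_i<r$. Likewise $W=\bigoplus W_i$, with
$w_i=\dim W_i\leq r_i$ and $\sum w_i=w$. So there is an $i$ with $r_i>0$ and
$w_i/r_i\leq w/r$, and therefore $w_i/r_i\leq w/r-1/r^2$. The endomorphism
\[
\phi=\prod_{j\neq i}(\gamma-\zeta^j)
\]
has image of dimension $g'=r_i(p-1)/2$ and maps $W$ onto $W_i$. Thus
$|\phi(\bar W)|^{1/g'}=\theta^{w_i/r_i}$, and \eqref{eq:gain} follows from
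Lemma~\ref{le:good}.

\emph{Suppose $J$ has toric rank $t\geq1$ over $R$.} The character group is a
$\Z[\zeta]$-module, so $t=s(p-1)$ with $0<s\leq r/2$. The groups $W^t$ and
$W/W^f$ are $\F_\lambda$-spaces, of dimensions $w'$ and $w''$, say.

Let $\tau$ generate tame inertia over $R$. The map
\[
\tau-1:\ J[\ell]/J[\ell]^f\ra J[\ell]^t
\]
is the reduction modulo $\ell$ of the inclusion $\Lambda\subset\Hom(X,\Z)$.
Since $\ell\nmid|\Phi_q|$, it is an isomorphism. As $W$ is stable under $\tau$,
we get $w''\leq w'$. Hence either $w''/s\leq w/r-1/r^2$ or
$w'/s\geq w/r+1/r^2$. The quantity in Lemma~\ref{le:toric}(b) therefore
satisfies
\[
\delta\gg\max\big(\theta^{\,w/r-w''/s},\ \theta^{\,w'/s-w/r}\big)
\geq\theta^{1/r^2},
\]
and \eqref{eq:gain} holds again.

Now combine Proposition~\ref{pr:det} with \eqref{eq:weight} and
\eqref{eq:gain}. Since $\log M\ll\log\ell\ll H$, we obtain
\[
\theta^{1/r^2}H\ll H .
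\]
This bounds $\ell$, and proves (a).

Let $r$ be prime. By (a), $J[\lambda]$ is irreducible. If it is not absolutely
irreducible, the image of Galois lies in a subfield of
$\End_{\F_\lambda}J[\lambda]$ of degree $r$ over $\F_\lambda$. But $\Sigma$ is
not empty, so by the two cases above the image contains either an element with
two distinct eigenvalues in $\F_\lambda$ or a nontrivial unipotent element.
Neither can lie in such a field. This proves (b).
\end{proof}

\begin{thm}
Let $p\geq5$ be prime, let $n\geq4$, and assume $abc$ for $K$. If $C$ is split
over $K$ and $J$ is general, then $J$ has no $K$-rational subgroup of prime
order $\ell>\ell_0(K,p,n)$.
\label{th:isogeny}
\end{thm}

\begin{proof}
Such a subgroup has nonzero projection to some $J[\lambda]$, and the projection
spans a Galois-stable line. This contradicts Proposition~\ref{pr:irred}(a).
\end{proof}

It remains to rule out the irreducible subgroups that are not large. We begin
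with the group theory.

\begin{lem}
Let $r$ be prime, and let $\ell$ be large in terms of $r$. Let
$\Gamma\subset\GL_r(\bar\F_\ell)$ be a finite irreducible group that does not
permute $r$ independent lines. Then one of the following holds:
\begin{itemize}
\item[(i)] the projective image of $\Gamma$ has order bounded in terms of $r$;
\item[(ii)] $r$ is odd, and $\Gamma$ is conjugate to a subgroup of
$\bar\F_\ell^\times\times\SO_r(\bar\F_\ell)$;
\item[(iii)] $\Gamma$ contains a conjugate of $\SL_r(\F)$ or $\SU_r(\F)$, for a
finite field $\F$ of characteristic $\ell$.
\end{itemize}
\label{le:group}
\end{lem}

\begin{proof}
By Clifford's theorem, every normal subgroup of $\Gamma$ is scalar or
irreducible. By Larsen and Pink \cite[Th.~0.2]{lp}, $\Gamma$ has normal
subgroups $\Gamma_3\subset\Gamma_2\subset\Gamma_1$ such that $\Gamma_3$ is an
$\ell$-group, $\Gamma_2/\Gamma_3$ is abelian, $\Gamma_1/\Gamma_2$ is a product
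of simple groups of Lie type in characteristic $\ell$, and $[\Gamma:\Gamma_1]$
is bounded. Thus $\Gamma_3$ is trivial and $\Gamma_2$ is scalar. If
$\Gamma_1=\Gamma_2$, then (i) holds.

Otherwise $S=[\Gamma_1,\Gamma_1]$ is an irreducible central product of
quasisimple groups. A representation of prime dimension is not a nontrivial
tensor product, so there is just one factor. For the same reason, Steinberg's
theorems~\cite{steinberg} show that the representation of $S$ comes, up to a
Frobenius twist, from a restricted irreducible representation of a simply
connected simple algebraic group. Restricting to the groups $\SL_2$ attached to
simple roots, we see that the coordinates of the highest weight are less than
$r$. For large $\ell$ the corresponding Weyl module is therefore irreducible.
So the complex representation with the same highest weight has dimension $r$.

By Gabber's theorem \cite[Th.~1.6]{katz}, an irreducible semisimple subalgebra
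of $\mathfrak{gl}_r(\C)$, with $r$ prime, is $\mathfrak{sl}_r$,
$\mathfrak{so}_r$, the image of $\mathfrak{sl}_2$ under $\mathrm{Sym}^{r-1}$, or
$\mathfrak g_2$ with $r=7$. The first case gives (iii). In all other cases $r$
is odd and the highest weight is self-dual. Then $S$ preserves a symmetric
form, unique up to scalars, and its normalizer $\Gamma$ consists of
similitudes. This is (ii).
\end{proof}

\begin{thm}
Let $p\geq5$ and $r<p$ be primes, and assume $abc$ for $K$. There is a constant
$\ell_0(K,p)$ with the following property. If $C$ is split over $K$ with $r+2$
branch points, $J$ is general, and $\lambda$ divides a prime $\ell>\ell_0$,
then the image of $\bar\rho_{C,\lambda}$ contains a
$\GL_r(\bar\F_\ell)$-conjugate of $\SL_r(\F)$ or $\SU_r(\F)$, for some finite
field $\F$ of characteristic $\ell$. If $\ell\equiv1\pmod p$, it contains
$\SL_r(\F_\ell)$.
\label{th:serre}
\end{thm}

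\begin{proof}
The image $\Gamma$ is absolutely irreducible by Proposition~\ref{pr:irred}(b).
If it permuted $r$ independent lines, it would become diagonal over a Galois
extension of degree dividing $r!$. This degree is prime to $p$, so that too is
excluded by Proposition~\ref{pr:irred}(b). We now eliminate cases (i) and (ii)
of Lemma~\ref{le:group} by means of inertia at $\ell$. We may assume that $\ell$
is unramified in $K$.

Some eigenvalue of $\zeta$ on $\Lie J$ has multiplicity different from $0$ and
$r$. Otherwise the complex structure on $H_1(J,\R)$ would lie in
$\Q(\zeta)\otimes\R$, and every $\Z[\zeta]$-linear endomorphism of $H_1(J,\Z)$
would come from an endomorphism of $J$.

Embed $\Q(\zeta)$ in $\Qbar_\ell$ by means of $\lambda$. For each embedding
$\sigma:K\ra\Qbar_\ell$, the determinant of the $\lambda$-adic Tate module has a
Hodge--Tate weight $d_\sigma\in[0,r]$. It is the multiplicity, on
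$\Lie J\otimes_{K,\sigma}\Qbar_\ell$, of the image of $\zeta$ as an eigenvalue.
As $\sigma$ varies, all the multiplicities of $\zeta$ on $\Lie J$ occur. So we
may choose a place $v\mid\ell$ induced by some $\sigma$ with $0<d_\sigma<r$.

Let $I$ be the inertia group of $K_v(\ell^{1/p})$. The variety $J$ is
semistable over this field. Let $\omega_1,\dots,\omega_N$ be the fundamental
characters of $I$ of a sufficiently divisible level $N$. The determinant is a
crystalline character over this field, so on $I$ it is the product of the
Lubin--Tate characters of $K_v$ raised to the powers $d_\sigma$
\cite[App.~B]{conrad}. Hence
\[
\det\bar\rho_{C,\lambda}|_I=\prod_i\omega_i^{\,p\,d_i},\qquad 0\leq d_i\leq r,
\]
where some $d_i$ is not divisible by $r$. On the other hand, by Raynaud
\cite[Cor.~3.4.4]{raynaud}, every character in the semisimplification of
$\bar\rho_{C,\lambda}|_I$ has the form $\prod\omega_i^{b_i}$ with
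$0\leq b_i\leq p$. Exponents in the range $[0,\ell-2]$ are determined by the
character.

We claim that in cases (i) and (ii) the determinant on $I$ is the $r$th power
of one of these characters. In case (i) their ratios have bounded order, so for
large $\ell$ they are all equal. In case (ii) the determinant is the $r$th
power of the projection to $\bar\F_\ell^\times$. This projection is one of the
characters, because tame inertia is procyclic and every element of $\SO_r$ has
the eigenvalue $1$. In either case $rb_i=pd_i$ for all $i$. Since $r\neq p$,
every $d_i$ is divisible by $r$, a contradiction.

So (iii) holds. If $\F_\lambda=\F_\ell$, consideration of traces shows that the
group in (iii) is $\SL_r(\F_\ell)$.
\end{proof}

\section{Uniform boundedness of torsion}

We now let the number field vary, and we drop the condition that the branch
points be rational.

\begin{thm}
Assume $abc$ in bounded degree. Let $C$ be a curve of genus $g\geq2$ over a
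number field $K$ of degree $d$ which is geometrically a cyclic cover of the
line of prime degree $p\geq5$. If its Jacobian $J$ is $\zeta$-simple, and in
particular if it is geometrically simple, then $|J(K)_{\rm tors}|$ is bounded in
terms of $g$ and $d$ alone.
\label{th:torsion}
\end{thm}

In this section ``bounded'' means bounded in terms of $g$ and $d$. In
particular $p$ and $n$ are bounded. The automorphism group of $C$ has bounded
order, so there is a Galois extension $F/\Q$ of bounded degree, containing $K$,
over which $C$ is split with $c=1$. Put
\[
A=\Res_{F/\Q}J,\qquad A_F=\prod_{\sigma\in\Gal(F/\Q)}J^\sigma,\qquad H=1+h(C).
\]
Let $L$ be the exterior product of the conjugates of the bundle on $J$. Its
class is defined over $\Q$, and $(A_F,L)$ has size $\ll H$. We will bound
$A(\Q)_{\rm tors}=J(F)_{\rm tors}$.

The argument passes to abelian subvarieties of $A$. These can have far fewer
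bad primes than $A$ does, so we need the following.

\begin{prop}
Let $B\neq0$ be an abelian subvariety of $A$, defined over $\Q$ and of bounded
degree. Let $\Sigma$ be the set of primes at which $B$ has bad reduction. Then
$H\ll1+\wt(\Sigma)$.
\label{pr:szpiro}
\end{prop}

\begin{proof}
We may assume $n\geq4$. Let $\mathrm{pr}:A_F\ra J$ be the projection and
$\mathrm{pr}^\dagger$ its adjoint. By the universal property of restriction of
scalars, $\mathrm{pr}(B)\neq0$. Since $J$ is $\zeta$-simple, the map
\[
\psi:B^p\ra J,\qquad(x_i)\mapsto\sum_i\zeta^i\,\mathrm{pr}(x_i)
\]
is surjective.

The kernel of $\psi$ has a bounded number of components. To see this, note that
for some bounded integer $\nu\geq1$, the product of $\nu$ with the orthogonal
projector onto $B$ is an endomorphism $N_B$ of $A$. The endomorphism
$\sum_i\zeta^i\,\mathrm{pr}\,N_B\,\mathrm{pr}^\dagger\zeta^{-i}$ of $J$ is
positive definite, with eigenvalues at most $p\nu$. So it is an isogeny of
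bounded degree. It factors through $\psi$, and hence the cokernel of $\psi$ on
integral homology has bounded order $N$. This cokernel is the component group
of $\ker\psi$.

Let $q\notin\Sigma$ be a prime not dividing $pN$. Fix any embedding of $\Qbar$
in $\Qbar_q$, and put $k=\Q_q^{\rm ur}$. The torsion points of $B$ of order
prime to $q$ are defined over $k$, and such points are dense in $\ker\psi$. So
$B^p/\ker\psi$ is a model of $J$ over $k$ whose torsion of order prime to $q$
is rational. All its endomorphisms and polarizations are then defined over $k$.
In other words, for each $\tau\in\Gal(\bar k/k)$ there is an isomorphism
\[
u_\tau:J^\tau\ra J,
\]
compatible with $\zeta$ and with the principal polarizations, such that
$u_\tau(\tau x)=x$ for every torsion point $x$ of order prime to $q$.

By Torelli's theorem, one of $\pm u_\tau$ is induced by an isomorphism
$f_\tau:C^\tau\ra C$, which also commutes with $\zeta$. So
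$f_\tau(\tau P_i)=P_{\pi(i)}$ for a permutation $\pi$, and
\[
[P_i-P_j]=\pm[P_{\pi(i)}-P_{\pi(j)}]\qquad\text{for all }i,j .
\]
By Lemma~\ref{le:branch}, a relation that is nonzero modulo $p$ involves all
$n$ points. If $n\geq5$, it follows that $\pi$ preserves every pair $\{i,j\}$,
so $\pi$ is trivial. If $n=4$, then $\pi$ takes each pair to itself or to its
complement, so it lies in the Klein four-group.

In either case $\pi^2=1$ and $\pi$ preserves cross-ratios. Thus $\tau a_i=a_i$,
and $C$ is split over $k$. The automorphism $f_\tau^2$ fixes every $P_i$, so it
is a power of $\zeta$. Hence $\tau^2$ acts on $J[p]$ as a power of $\zeta$, and
by Lemma~\ref{le:ptors}(a) so does $\tau$. By Lemma~\ref{le:ptors}(b), $a_i$ and
$1-a_i$ are $p$th powers in $\Q_q^{\rm ur}$.

This holds for every embedding of $\Qbar$ in $\Qbar_q$. We conclude by applying
Lemma~\ref{le:abc} in the field $\Q(a_i)$, with $\Sigma$ enlarged by the primes
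dividing $pN$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:torsion}]
Suppose first that $H$ is bounded. Then there are finitely many possibilities
for the $a_i$, and so for $J$. Each has only finitely many torsion points of
bounded degree, by Northcott's theorem. We may therefore assume that $H$
exceeds any given constant.

Suppose we have an abelian subvariety $B\neq0$ of $A$, defined over $\Q$ and of
bounded degree, which contains a subgroup $W$ of bounded index in
$A(\Q)_{\rm tors}$. Initially we take $B=A$. We will find a subvariety of
smaller dimension, possibly zero, with the same properties. After at most
$\dim A$ steps we reach $B=0$, and the theorem follows.

Let $\Sigma$ be the set of bad primes of $B$. By Proposition~\ref{pr:szpiro},
$\wt(\Sigma)\gg H$. For $q\in\Sigma$ choose a place $v\mid q$ of $F$, and let
$R$ be the ring of integers of the completion of $F_v^{\rm ur}(B[15])$. Then
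$B$ is semistable over $R$, and $e$ is bounded. By \eqref{eq:phi} there is a
bounded $N$ such that we still have $\wt(\Sigma)\gg H$ after discarding the $q$
with $|\Phi_q|\geq N$. Replace $W$ by $N!\,W$. The index remains bounded, since
$W$ is generated by at most $2\dim B$ elements.

If $B$ has positive toric rank over $R$, we now have $W=W^f$. So
Lemma~\ref{le:toric}(b) applies with $\delta\geq m$.

If $B$ has good reduction over $R$, the inertia group of $\Q_q$ acts on the
special fibre by automorphisms preserving the class of $L$. Since $B$ has bad
reduction over $\Q_q$, one of them is an automorphism $\gamma\neq1$
\cite[\S2]{st}. The reductions of points of $B(\Q)$ are fixed by $\gamma$. So
Lemma~\ref{le:good} applies with $\phi=\gamma-1$ and $\phi(\bar W)=0$.

In both cases $G_v\gg m\log q$ once $m$ exceeds a constant. If no nonzero
section of $L^m$ on $B$ vanishes on $W$, then Proposition~\ref{pr:det} gives
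\[
mH\ll H+\log m .
\]
This fails for a suitable bounded square $m$. So some nonzero section vanishes
on $W$, and we apply Lemma~\ref{le:zero} with $\mathcal G=\Gal(\Qbar/\Q)$. It
gives a proper abelian subvariety $Y^0\subset B$, defined over $\Q$ and of
bounded degree, such that $W\cap Y^0$ has bounded index in $W$. This is the
subvariety we need.
\end{proof}

\end{document}
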